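\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,enumerate}
\usepackage[colorlinks]{hyperref}
\usepackage[a4paper,vmargin={2cm,3cm}]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remarks}{Remarks}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\CG}{\mathcal G}
\newcommand{\CV}{\mathcal V}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{A positive proportion of Pythagorean pairs are monochromatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $r$-coloring of $\{1,\dots,N\}$ contains $\gg_r N\log N$ monochromatic pairs $x,y$ with $x^2+y^2$ a square, provided $N$ is large. This is a positive proportion of all such pairs. The common factor of $x$ and $y$ can be prescribed up to a bounded multiple, and $y$ can be replaced by an arbitrarily long arithmetic progression. As a result, a two-parameter family of homogeneous quadratic equations is partition regular in all three variables. In contrast, for a leg and the hypotenuse there are finite colorings with only $O(N(\log N)^\varepsilon)$ monochromatic pairs. The lower bounds use no Fourier analysis or multiplicative functions. They come from van der Waerden's theorem and the action of $\GL_2(\Q)$ on binary quadratic forms.
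\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Counting results}
Erd\H{o}s and Graham asked whether every finite coloring of $\N$ has a monochromatic solution of
\begin{equation}\label{E:pyth}
x^2+y^2=z^2.
\end{equation}
The answer is yes for two colors \cite{HKM16,Le26} and for colorings induced by completely multiplicative functions \cite{AM26,FKM23}. For arbitrary finite colorings, Frantzikinakis, Klurman, and Moreira \cite{FKM23} proved that the two legs $x,y$ can be found in one color, and that the same is true of a leg and the hypotenuse. In \cite{FKM24} they extended this to the variables $x,y$ of $ax^2+by^2=cz^2$ when $ac$ or $bc$ is a square. These proofs combine the Gowers uniformity of aperiodic multiplicative functions \cite{FH17} with concentration estimates for pretentious ones. See \cite{Xi26} for quantitative work along these lines.

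Once a pattern is known to be partition regular, one wants to know how often it must occur. For linear systems this was settled by Frankl, Graham, and R\"odl \cite{FGR88}, and Prendiville \cite{Pr21} proved counting results for diagonal quadratic equations in five or more variables.

\begin{definition}
A \emph{Pythagorean triple} is a solution $(x,y,z)\in\N^3$ of \eqref{E:pyth}. We then call $(x,y)$ a \emph{Pythagorean pair}.
\end{definition}

There are $\asymp N\log N$ Pythagorean pairs in $[N]^2$. By compactness and dilation, the theorem of \cite{FKM23} gives $\gg_r N$ monochromatic ones, and we are not aware of a better lower bound. The analytic method does find many ratios $x/y$. However, it takes the common factor of $x$ and $y$ from a multiplicative F\o lner set that depends on the ratio, and such sets are very sparse. Our first result gives the correct order of magnitude.

\begin{theorem}\label{T:Pairs}
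For every $r\in\N$ there exists $\delta>0$ such that, for all sufficiently large $N$, every $r$-coloring of $[N]$ has at least $\delta N\log N$ monochromatic Pythagorean pairs.
\end{theorem}

The proof is independent of \cite{FH17,FKM23,FKM24}. In particular, it gives a short combinatorial proof that Pythagorean pairs are partition regular.

\subsection{Longer patterns and bounded common factors}
Theorem~\ref{T:Pairs} is a special case of a statement about longer patterns. Given a Pythagorean triple $(x,y,z)$ and $c\in\Q$, put
$$
y_c:=y+c\,(z-x).
$$
For instance, $y_0=y$, and $y_{-1}=x+y-z$ is the diameter of the circle inscribed in the triangle.

\begin{definition}
Let $F\subset\Q$ be finite, and fix a coloring of $[N]$. A Pythagorean triple is \emph{$F$-monochromatic} if the numbers $x$ and $y_c$, $c\in F$, are distinct elements of $[N]$ that all have the same color.
\end{definition}

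\begin{theorem}\label{T:Main}
For every $r\in\N$ and finite $F\subset\Q$ there exists $C\in\N$ such that every $r$-coloring of $[N]$ has the following properties:
\begin{enumerate}[(i)]
\item\label{I:k} For every $k\in\N$ with $k\le N/C$, there are at least $N/(Ck)$ triples that are $F$-monochromatic and satisfy
$\gcd(x,y)\in\{k,2k,\dots,Ck\}$.
\item\label{I:all} If $N\ge C^2$, there are at least $N\log N/(2C^2)$ triples that are $F$-monochromatic.
\end{enumerate}
\end{theorem}

\begin{remarks}
$\bullet$ Theorem~\ref{T:Pairs} is part~\eqref{I:all} with $F=\{0\}$.

$\bullet$ For $k=1$, part~\eqref{I:k} gives $\gg_r N$ monochromatic pairs whose greatest common divisor is bounded in terms of $r$. This is again the correct order. One cannot ask for coprime pairs, since the legs of a primitive triple have opposite parity.
\end{remarks}

Different choices of $F$ lead to other equations, some of them with every variable monochromatic.

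\begin{corollary}\label{C:equations}
Let $r\in\N$. For large $N$, every $r$-coloring of $[N]$ contains $\gg N\log N$ instances of each of the following. The implied constant depends on $r$ and on the fixed parameters $\beta,b,c,L$.
\begin{enumerate}[(i)]
\item\label{I:beta} For $\beta\in\Z\setminus\{\pm2\}$: distinct $x,u$ of the same color such that $x^2+\beta xu+u^2$ is a square.
\item\label{I:three} For distinct $b,c\in\Q$: distinct $x,u,w$ of the same color such that
\begin{equation}\label{E:three}
2(c-b)\,x\,(w-u)=\big((c-1)u-(b-1)w\big)\big((c+1)u-(b+1)w\big).
\end{equation}
\item\label{I:AP} For $L\in\N$: a progression $a,a+d,\dots,a+Ld$ with $d\in\N$, all of whose terms have the color of the integer $a(a+d)/d\in[N]$.
\end{enumerate}
\end{corollary}

For $(b,c)=(-1,1)$, equation \eqref{E:three} is $1/x+1/w=1/u$, whose partition regularity is due to Brown and R\"odl \cite{BR91}. For $(b,c)=(-1,0)$ it is
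$$
u^2+2xw=2u(x+w).
$$
So every finite coloring has an integer right triangle whose two legs and incircle diameter share a color. Non-diagonal equations that are linear in one variable, as \eqref{E:three} is, were studied by Frantzikinakis \cite{Fr25}. For a family of them he proved the associated recurrence property in finitely generated multiplicative systems. Corollary~\ref{C:equations} applies to all finite colorings.

Our method involves no averaging over the parameters of a triple, so these can also be restricted to sparse sets. Here is one example.

\begin{theorem}\label{T:Primes}
For every $r\in\N$ there exists $C\in\N$ such that every $r$-coloring of $\N$ has infinitely many monochromatic Pythagorean pairs of the form
$$
x=c_1p_1p_2,\qquad y=c_2p_3p_4,
$$
where $c_1,c_2\in[C]$ and $p_1,\dots,p_4$ are distinct primes.
\end{theorem}

\subsection{The hypotenuse}
In \cite{FKM23} the pairs $(x,y)$ and $(x,z)$ obey the same qualitative theorem. The next result shows that they behave quite differently when counted.

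\begin{theorem}\label{T:Hyp}
For every $\varepsilon>0$ there is a finite coloring of $\N$ such that, for all $N\ge3$, only $O_\varepsilon(N(\log N)^{\varepsilon})$ Pythagorean triples with $z\le N$ have $x$ and $z$ of the same color.
\end{theorem}

In particular, Theorem~\ref{T:Pairs} cannot be extended to all three variables of \eqref{E:pyth}. No bound of the form $N(\log N)^{\varepsilon}$, with $\varepsilon>0$ independent of the number of colors, can hold for monochromatic triples.

We stress what is not proved here. This article does not answer the question of Erd\H{o}s and Graham. It also does not treat equations parametrized by irreducible forms, such as $x^2+y^2=2z^2$, which are the subject of the two conjectures in \cite{FKM24}.

\subsection{Parametric form}
Let
$$
X(m,n):=m^2-n^2,\qquad Y_c(m,n):=2n(m+cn),\qquad Z(m,n):=m^2+n^2 .
$$
Then
\begin{equation}\label{E:ident}
X^2+Y_0^2=Z^2,\qquad Y_c=Y_0+c\,(Z-X).
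\end{equation}
For a binary quadratic form $Q$ and $g\in\GL_2(\Q)$, define
$$
(Q|g)(v):=\frac{Q(gv)}{\det g},
$$
where $v=(m,n)$ is read as a column vector. This is a linear right action, so $(Q|g)|h=Q|gh$. Scalar matrices act trivially, and the discriminant is preserved. Hence $\GL_2(\Q)$ acts on
$$
\CV:=\{\alpha m^2+2\beta mn+\gamma n^2\colon \alpha,\beta,\gamma\in\Q,\ \beta^2-\alpha\gamma=1\},
$$
a set that contains $X$ and every $Y_c$. The identities \eqref{E:ident} remain valid when one matrix $g$ is applied to all the forms in them.

\begin{definition}
Fix a finite non-empty set $F\subset\Q$. A \emph{configuration} is a set of the form
$$
\CC_g:=\{X|g\}\cup\{Y_c|g\colon c\in F\},\qquad g\in\GL_2(\Q).
$$
A finite set $V\subset\CV$ is \emph{$r$-Ramsey for $F$} if every coloring of $V$ with at most $r$ colors has a monochromatic configuration contained in $V$.
\end{definition}

All our positive results are deduced from the following statement, in which the colored objects are forms instead of integers.

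\begin{theorem}\label{T:Forms}
For every $r\in\N$ and every finite non-empty $F\subset\Q$, some finite subset of $\CV$ is $r$-Ramsey for $F$.
\end{theorem}

\subsection{Notation}
We write $\N=\{1,2,\dots\}$ and $[N]=\{1,\dots,N\}$. The letter $p$ denotes a prime. We write $A\ll B$ or $A=O(B)$ if $|A|$ is at most a constant multiple of $B$, with subscripts showing what the constant depends on, and $A\asymp B$ if $A\ll B\ll A$. For $V\subset\CV$ we put $V|g:=\{Q|g\colon Q\in V\}$.

\section{Roadmap to the proofs}

\subsection{Proof plan for Theorem~\ref{T:Forms}}
A form in $\CV$ has two distinct roots in $\Q\cup\{\infty\}$, so it can be drawn as a geodesic in the upper half-plane. The forms $Y_c$ are vertical lines, and forms with $\alpha\ne0$ are semicircles. When $F=\{0\}$, a configuration consists of two geodesics that meet at a right angle. We use two facts:
\begin{itemize}
\item Every semicircle lies in a configuration whose other members are vertical lines. For $F=\{0\}$, take the line through its center.
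\item The matrices fixing $\infty$ move vertical lines by affine maps. By van der Waerden's theorem, any finite set of vertical lines can therefore be moved to a monochromatic one.
\end{itemize}
Start with a set that is Ramsey for $r-1$ colors, and move it so that all its members are semicircles. Attach vertical lines to each of them, and move the whole picture until these lines have a single color. Either one of the semicircles now has this color, or the semicircles use only $r-1$ colors.

This induction is not our invention. It is Tutte's construction of triangle-free graphs with large chromatic number \cite{De54}, in the geometric form used by Davies, Keller, Kleist, Smorodinsky, and Walczak \cite{DKKSW} to solve Ringel's circle problem. They combine Gallai's theorem with inversions of the plane, and they also treat circles that cross at a given angle. What we add is that a one-dimensional version of the construction can be carried out over $\Q$, with forms of one fixed discriminant, and that it then produces Pythagorean pairs.

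\subsection{From forms to integers}
Let $V$ be the set given by Theorem~\ref{T:Forms}. After clearing denominators, a coloring of the integers induces a coloring of $V$ for each $k\in\N$ and almost every point $v$: the form $Q$ receives the color of $k\,|Q(v)|$. Each pair $(k,v)$ therefore yields a monochromatic Pythagorean pair. All members of $V$ have degree two, so $\asymp N\log N$ pairs $(k,v)$ fit below $N$, and the count follows as in Varnavides' argument \cite{Va59}. This is done in Section~\ref{S:Count}. All members of $V$ also split over $\Q$, so the Green--Tao--Ziegler theorem can be applied to $v$. This gives Theorem~\ref{T:Primes} in Section~\ref{S:Primes}.

Theorem~\ref{T:Hyp} is proved in Section~\ref{S:Hyp}. It rests on the fact that primes $p\equiv3\pmod4$ often divide a primitive leg, but never a primitive hypotenuse. Counts of prime factors were used for a related purpose by Gyarmati and Ruzsa \cite{GR12}.

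\section{A Ramsey theorem for binary quadratic forms}

\subsection{Two elementary facts}
We use van der Waerden's theorem \cite{vdW27}: for all $r,L\in\N$ there is $W\in\N$ such that every $r$-coloring of $[W]$ has a monochromatic progression $a,a+d,\dots,a+Ld$ with $d\in\N$.

\begin{lemma}\label{L:vdW}
Let $E\subset\Q$ be finite and non-empty, and let $r\in\N$. There is a finite set $H$ of upper triangular matrices in $\GL_2(\Q)$ such that, for every $r$-coloring of
$\{Y_e|h\colon e\in E,\ h\in H\}$,
the set $\{Y_e|h\colon e\in E\}$ is monochromatic for some $h\in H$.
\end{lemma}

\begin{proof}
For $s,t\in\Q$ with $t\ne0$, let $h_{s,t}:=\left(\begin{smallmatrix}1&s\\0&t\end{smallmatrix}\right)$. Then
$$
(Y_e|h_{s,t})(m,n)=\frac{2tn\,(m+sn+etn)}{t}=Y_{s+te}(m,n).
$$
Choose $e_0\in\Q$ and $D,L\in\N$ such that $D(e-e_0)\in\{0,\dots,L\}$ for all $e\in E$. Let $W$ be given by van der Waerden's theorem for $r$ and $L$. For every progression $a,\dots,a+Ld$ in $[W]$, put into $H$ the matrix $h_{s,t}$ with $t=Dd$ and $s=a-te_0$. For this matrix, $s+tE$ is a subset of the progression.

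Given an $r$-coloring of the forms in the statement, give $j\in[W]$ the color of $Y_j$ if this form is colored, and any of the $r$ colors otherwise. A monochromatic progression in $[W]$ provides the required $h$.
\end{proof}

\begin{lemma}\label{L:attach}
Let $Q=\alpha m^2+2\beta mn+\gamma n^2\in\CV$ with $\alpha\ne0$, and let $g_Q:=\left(\begin{smallmatrix}\alpha&\beta\\0&1\end{smallmatrix}\right)$. Then
$$
X|g_Q=Q\qquad\text{and}\qquad Y_c|g_Q=Y_{(\beta+c)/\alpha}\quad\text{for all } c\in\Q.
$$
\end{lemma}

\begin{proof}
Since $\beta^2-1=\alpha\gamma$, we have
$$
(X|g_Q)(m,n)=\frac{(\alpha m+\beta n)^2-n^2}{\alpha}=\alpha m^2+2\beta mn+\gamma n^2.
$$
Also $(Y_c|g_Q)(m,n)=2n(\alpha m+\beta n+cn)/\alpha$, which is $Y_{(\beta+c)/\alpha}(m,n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:Forms}}
Fix $F$ and induct on $r$. Any single configuration is $1$-Ramsey. Let $r\ge2$, and suppose that $V\subset\CV$ is $(r-1)$-Ramsey.

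Since $\CC_g|h=\CC_{gh}$, the set $V|h$ is $(r-1)$-Ramsey for every $h\in\GL_2(\Q)$. The coefficient of $m^2$ in $Q|h$ is the value of $Q$ at the first column of $h$, divided by $\det h$. The finitely many forms in $V$ vanish on only finitely many lines, so we can choose this column off all of them. We may thus assume that every $Q\in V$ has the form
$$
Q=\alpha_Qm^2+2\beta_Qmn+\gamma_Qn^2\quad\text{with}\quad\alpha_Q\ne0 .
$$
Let
$$
E:=\{(\beta_Q+c)/\alpha_Q\colon Q\in V,\ c\in F\},\qquad S:=\{Y_e\colon e\in E\}.
$$
By Lemma~\ref{L:attach},
\begin{equation}\label{E:attach}
\CC_{g_Q}\subset\{Q\}\cup S\qquad\text{for every } Q\in V.
\end{equation}
Let $H$ be the set given by Lemma~\ref{L:vdW} for $E$ and $r$. We claim that
$$
V':=\bigcup_{h\in H}(V\cup S)|h
$$
is $r$-Ramsey.

Consider an $r$-coloring of $V'$. By Lemma~\ref{L:vdW} there is $h\in H$ such that all members of $S|h$ have the same color, say red. There are two cases.
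\begin{itemize}
\item Suppose that $Q|h$ is red for some $Q\in V$. By \eqref{E:attach}, the configuration $\CC_{g_Qh}$ is contained in $\{Q|h\}\cup (S|h)$. So it lies in $V'$ and is red.
\item Suppose that no member of $V|h$ is red. Then $V|h$ is colored with at most $r-1$ colors. It is $(r-1)$-Ramsey, so it contains a monochromatic configuration.
\end{itemize}
This proves the claim and completes the induction. \qed

\section{Proof of the counting results}\label{S:Count}

\subsection{Proof of Theorem~\ref{T:Main}}
Enlarging $F$ only strengthens the statement, so we assume that $0,1\in F$. By Theorem~\ref{T:Forms}, there is a finite set $V\subset\CV$ that is $2r$-Ramsey for $F$.

For each configuration contained in $V$, choose one matrix $g$ that represents it, and let $\CG$ be the finite set of these matrices. Scalars act trivially, so we may take them to have integer entries. Choose $K\in\N$ that is divisible by $\det g$ for every $g\in\CG$, and such that $KQ$ has integer coefficients for every $Q\in V$. Choose $B\in\N$ such that
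$$
K\,|Q(m,n)|\le B\max(m,n)^2\qquad\text{for all } Q\in V \text{ and } m,n\in\N.
$$

Let $U$ be the set of coprime pairs $v\in\N^2$ for which the numbers $Q(v)$, $Q\in V$, are nonzero and pairwise distinct. A nonzero binary quadratic form vanishes at no more than two coprime pairs in $\N^2$, so $U$ omits only finitely many coprime pairs. As $6/\pi^2>1/2$, there is $M_0\in\N$ with
\begin{equation}\label{E:U}
|U\cap[M]^2|\ge M^2/2\qquad\text{for all } M\ge M_0 .
\end{equation}
We take
$$
C:=\max\{2K^2,\ 16B|\CG|,\ BM_0^2\},
$$
which depends only on $r$ and $F$. Let $\chi$ be an $r$-coloring of $[N]$, let $k\le N/C$, and put $M:=\lfloor\sqrt{N/(Bk)}\rfloor$. Then $M\ge M_0$ and $M^2\ge N/(4Bk)$.

\medskip
\noindent{\bf Each point gives a triple.}
Let $v\in U\cap[M]^2$. For $Q\in V$, the number $kK|Q(v)|$ is an element of $[N]$. Color $Q$ by the pair
$$
\big(\chi(kK|Q(v)|),\ \operatorname{sign}Q(v)\big).
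$$
This uses at most $2r$ colors, so $\CC_g$ is monochromatic for some $g\in\CG$. Let $\sigma\in\{\pm1\}$ be the common sign of its members at $v$, and define the integers
\begin{equation}\label{E:xyz}
(x,y,z):=\frac{\sigma kK}{\det g}\,\big(X(gv),\,Y_0(gv),\,Z(gv)\big).
\end{equation}
By \eqref{E:ident} we have $x^2+y^2=z^2$, and
$$
x=kK\,\big|(X|g)(v)\big|,\qquad y+c(z-x)=kK\,\big|(Y_c|g)(v)\big|\quad\text{for } c\in F.
$$
These numbers are elements of $[N]$ of the same color. They are distinct because $v\in U$ and the forms $X|g$ and $Y_c|g$, $c\in F$, are distinct. In particular $x>0$, $y>0$, and $y+z-x>0$, since $0,1\in F$. If $z\le0$, then $|z|\ge y$ would give $y+z-x<0$. So $z>0$, and $(x,y,z)$ is an $F$-monochromatic Pythagorean triple.

\medskip
\noindent{\bf The common factor.}
Write $gv=tv'$, where $t\in\N$ and $v'\in\Z^2$ has coprime coordinates. Multiplying by the adjugate of $g$ shows that $t$ divides both coordinates of $(\det g)\,v$, so $t\mid\det g$. Moreover, $e:=\gcd(X(v'),Y_0(v'))$ is $1$ or $2$. By \eqref{E:xyz},
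$$
\gcd(x,y)=k\cdot\frac{K}{|\det g|}\cdot t^2e .
$$
Hence $\gcd(x,y)/k$ is a positive integer, and it is at most $2K|\det g|\le2K^2\le C$.

\medskip
\noindent{\bf Multiplicity.}
Suppose that a given triple $(x,y,z)$ arises from the point $v$ and the matrix $g$. Then $v$ is a zero of the form $y\cdot(X|g)-x\cdot(Y_0|g)$, which is nonzero because $X$ and $Y_0$ are linearly independent. So each triple arises from at most $2|\CG|$ points. By \eqref{E:U}, the number of distinct triples obtained is at least
$$
\frac{M^2}{4|\CG|}\ge\frac{N}{16B|\CG|k}\ge\frac{N}{Ck}.
$$
This proves part~\eqref{I:k}.

For part~\eqref{I:all}, observe that a given triple is counted in part~\eqref{I:k} for at most $C$ values of $k$, since $k=\gcd(x,y)/j$ for some $j\in[C]$. The number of $F$-monochromatic triples is therefore at least
$$
\frac1C\sum_{k\le N/C}\frac{N}{Ck}\ge\frac{N}{C^2}\log\frac NC\ge\frac{N\log N}{2C^2}
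$$
when $N\ge C^2$. \qed

\subsection{Proof of Corollary~\ref{C:equations}}
For every Pythagorean triple and $c\in\Q$, expanding and using \eqref{E:pyth} gives
\begin{align}
x^2+2c\,xy_c+y_c^2&=(z+cy)^2,\label{E:id1}\\
y_{1}\,y_{-1}&=2x(z-x).\label{E:id2}
\end{align}
In each case we apply part~\eqref{I:all} of Theorem~\ref{T:Main}, and check that each instance comes from at most two triples.

For part~\eqref{I:beta}, take $c=\beta/2$, $F=\{c\}$, and $u=y_c$. By \eqref{E:id1}, the integer $x^2+\beta xu+u^2$ is the square of a rational number, and hence of an integer. The pair $(x,u)$ determines $y+cz=u+cx$, and it determines $z+cy$ up to sign. Since $c\ne\pm1$, this leaves at most two choices for $(y,z)$.

For part~\eqref{I:three}, take $F=\{b,c\}$, $u=y_b$, and $w=y_c$. Then
$$
z-x=\frac{w-u}{c-b},\qquad y_{1}=\frac{(c-1)u-(b-1)w}{c-b},\qquad y_{-1}=\frac{(c+1)u-(b+1)w}{c-b}.
$$
Substituting these into \eqref{E:id2} gives \eqref{E:three}. The same formulas show that $(x,u,w)$ determines the triple.

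For part~\eqref{I:AP}, take $F=\{-1,1,3,\dots,2L-1\}$, $a=y_{-1}$, and $d=2(z-x)$. Then $a+jd=y_{2j-1}$ for $0\le j\le L$, and \eqref{E:id2} says that $x=a(a+d)/d$. The pair $(a,d)$ determines the triple. \qed

\section{Legs with few prime factors}\label{S:Primes}

\subsection{Known result about linear forms in the primes}
We need the following case of \cite[Corollary~1.9]{GT10}, which is unconditional by \cite{GT12,GTZ12}.

\begin{theorem}\label{T:GTZ}
Let $\lambda_1,\dots,\lambda_s\colon\Z^2\to\Z$ be pairwise linearly independent linear forms that are all positive on a non-empty open convex cone $\Lambda\subset\R^2$. Then there are infinitely many $w\in\Lambda\cap\Z^2$ for which $1+\lambda_1(w),\dots,1+\lambda_s(w)$ are all prime.
\end{theorem}

The local conditions required in \cite{GT10} hold here, because at $w=0$ all the affine forms take the value $1$.

\subsection{Proof of Theorem~\ref{T:Primes}}
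Let $V\subset\CV$ be $r$-Ramsey for $F=\{0\}$. The discriminant of each form in $\CV$ is $4$, so each such form is a product of two independent rational linear forms. We can therefore find pairwise independent integer linear forms $\ell_1,\dots,\ell_s$ and $K\in\N$ such that
$$
KQ=\kappa_Q\,\ell_{i(Q)}\,\ell_{j(Q)}\qquad\text{for every } Q\in V,
$$
where $\kappa_Q$ is a nonzero integer and $i(Q)\ne j(Q)$.

Choose $v_0\in\Z^2$ with $\ell_i(v_0)\ne0$ for all $i$. Put $D:=\prod_i|\ell_i(v_0)|$ and $\lambda_i:=D\,\ell_i/\ell_i(v_0)$. The forms $\lambda_i$ have integer coefficients, are pairwise independent, and satisfy
$$
\ell_i(v_0+Dw)=\ell_i(v_0)\,\big(1+\lambda_i(w)\big).
$$
They are all positive at $v_0$, and any two of them agree only on a line. So there is a non-empty open convex cone $\Lambda$ on which they are pairwise distinct and bounded below by a positive multiple of $|w|$.

By Theorem~\ref{T:GTZ}, there are infinitely many $w\in\Lambda\cap\Z^2$ for which the numbers $q_i:=1+\lambda_i(w)$ are all prime. These primes are distinct, and they tend to infinity with $|w|$. For such a point $w$, put $v:=v_0+Dw$. Then
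$$
K|Q(v)|=c_Q\,q_{i(Q)}\,q_{j(Q)},\qquad c_Q:=|\kappa_Q\,\ell_{i(Q)}(v_0)\,\ell_{j(Q)}(v_0)|\in\N.
$$
Let $C:=\max_{Q\in V}c_Q$, which depends only on $r$.

Given an $r$-coloring of $\N$, give $Q\in V$ the color of $K|Q(v)|$. There is a monochromatic configuration $\{X|g,\,Y_0|g\}\subset V$, so the integers
$$
x:=K\,|(X|g)(v)|,\qquad y:=K\,|(Y_0|g)(v)|
$$
have the same color. By \eqref{E:ident}, the integer $x^2+y^2$ is the square of a rational number, so $(x,y)$ is a Pythagorean pair. The forms $X$ and $Y_0$ have no common linear factor, and so neither do $X|g$ and $Y_0|g$. Thus the four primes $q_i$ that appear in $x$ and $y$ are distinct. Letting $|w|\to\infty$ gives infinitely many such pairs. \qed

\section{Colorings with few monochromatic triples}\label{S:Hyp}

For $n\in\N$, let $\Omega^*(n)$ be the number of prime factors $p\equiv3\pmod4$ of $n$, counted with multiplicity.

\subsection{A preliminary estimate}
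\begin{lemma}\label{L:moment}
Let $0<\rho\le2$ and $N\ge3$. Then
$$
\sum_{(x_0,y_0,z_0)}\frac{\rho^{\Omega^*(x_0)}}{z_0}\ll_\rho(\log N)^{\rho},
$$
where the sum is over the primitive Pythagorean triples with $z_0\le N$.
\end{lemma}

\begin{proof}
We use the following standard bound \cite[Theorem~III.3.5]{Te15}. Let $f\ge0$ be multiplicative. Suppose that $\sum_{p\le T}f(p)\log p\ll T$, and that $\sum_p\sum_{\nu\ge2}f(p^\nu)p^{-\nu}\log p^\nu$ converges. Then for $T\ge2$,
$$
\sum_{s\le T}f(s)\ll_f\frac{T}{\log T}\sum_{s\le T}\frac{f(s)}{s}.
$$
The function $f=\rho^{\Omega^*}$ satisfies these hypotheses, because $f(2)=1$ and $f(p)\le2$ for all $p\ge3$. By Mertens' estimates for the residue classes modulo $4$,
\begin{equation}\label{E:HR}
\sum_{s\le T}\rho^{\Omega^*(s)}\ll_\rho\frac{T}{\log T}\prod_{p\le T}\Big(1-\frac{f(p)}p\Big)^{-1}\ll_\rho T(\log T)^{(\rho-1)/2}.
\end{equation}

Every primitive triple with $z_0\le N$ satisfies
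$$
(x_0,z_0)=(2st,\ s^2+t^2)\qquad\text{or}\qquad (x_0,z_0)=\big(st,\ (s^2+t^2)/2\big)
$$
for some positive integers $s,t\le2\sqrt N$. In both cases $\Omega^*(x_0)=\Omega^*(s)+\Omega^*(t)$. By \eqref{E:HR} with $T=2^i$, the pairs with $2^{i-1}\le\max(s,t)<2^i$ contribute $O_\rho(i^{\rho-1})$ to the sum. Summing over $1\le i\ll\log N$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{T:Hyp}}
Choose $\eta\in(0,1)$ with $\eta+\eta\log(1/\eta)\le\varepsilon$, and then $J\in\N$ with $(J-1)\eta\log2\ge2$. Let $L(n):=\lceil\log\log(n+2)\rceil\ge1$, and color $n\in\N$ by the pair
$$
\Big(L(n)\bmod2,\quad \Big\lfloor\frac{\Omega^*(n)}{\eta L(n)}\Big\rfloor\bmod J\Big).
$$
This uses at most $2J$ colors.

There are $O(\sqrt N\log N)$ Pythagorean triples with $z\le\sqrt N$. So it suffices to count the triples with $\sqrt N<z\le N$ in which $x$ and $z$ have the same color. Write such a triple as $k\cdot(x_0,y_0,z_0)$ with $(x_0,y_0,z_0)$ primitive.

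From $x^2=(z-y)(z+y)$ we get $x<z<x^2$. It follows that
$$
0\le\log\log(z+2)-\log\log(x+2)\le\log2,
$$
so $L(z)-L(x)\in\{0,1\}$. The first coordinate of the color then forces $L(x)=L(z)=:L$. Note that $L=\log\log N+O(1)$.

No prime $p\equiv3\pmod4$ divides $z_0$, and hence
$$
\Omega^*(x)-\Omega^*(z)=\Omega^*(x_0)\ge0 .
$$
The integer parts of $\Omega^*(x)/(\eta L)$ and $\Omega^*(z)/(\eta L)$ are congruent modulo $J$, so they are equal or differ by at least $J$. Therefore
$$
\Omega^*(x_0)<\eta L\qquad\text{or}\qquad\Omega^*(x_0)>(J-1)\eta L .
$$
In the first case $\eta^{\Omega^*(x_0)}\gg_\varepsilon(\log N)^{-\eta\log(1/\eta)}$. In the second case $2^{\Omega^*(x_0)}\ge e^{2L}\gg(\log N)^2$. So in either case
$$
1\ll_\varepsilon(\log N)^{\eta\log(1/\eta)}\,\eta^{\Omega^*(x_0)}+(\log N)^{-2}\,2^{\Omega^*(x_0)} .
$$
Each primitive triple has at most $N/z_0$ multiples with $z\le N$. Applying Lemma~\ref{L:moment} with $\rho=\eta$ and with $\rho=2$, we find that the number of triples under consideration is
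$$
\ll_\varepsilon N(\log N)^{\eta\log(1/\eta)+\eta}+N\ll N(\log N)^\varepsilon .
$$
This completes the proof. \qed

\end{document}
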